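\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{pbm}[equation]{Problem}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\nx{\langle x\rangle}
\newcommand\hh{\mathsf h}

\begin{document}

\title{The finitary and almost Borel structure of Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify irreducible finite state Markov chains up to finitary isomorphism with finite expected coding time. The period, the beta function, the ratio group and its canonical coset form a complete set of invariants. This proves the Good Finitary Conjecture. The isomorphism can be chosen to have magic words, so that its coding times have exponential tails.

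We deduce that the beta function alone classifies chains up to such isomorphisms between finite covers. We also obtain a weighted version of the almost-Borel classification of Hochman and Boyle--Buzzi, for the measures interior to the weight-per-symbol polytope.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Entropy and period classify irreducible shifts of finite type in several senses: up to almost topological conjugacy \cite{AM}, and up to Borel isomorphism modulo periodic orbits and null sets \cite{H,BB}. Boyle and Buzzi \cite{BB} extended the second classification to reducible countable state shifts and applied it to surface diffeomorphisms.

A Markov chain is a shift of finite type whose edges carry weights, and these classifications forget the weights. In this paper we classify with the weights retained.

\subsection{Markov chains}
A \emph{Markov chain} $P$ is a finite strongly connected directed graph, not a single cycle, with positive numbers $P(e)$ on its edges which sum to $1$ over the edges leaving each vertex. It defines an edge shift $(X_P,S)$ and a stationary Markov measure $\mu_P$. (See Sec.~\ref{s.back} for further definitions.)

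Keane and Smorodinsky \cite{KS} proved that chains of equal entropy and period are finitarily isomorphic. Parry \cite{P} discovered that in general the code cannot have finite expected coding time. The known obstructions are contained in two invariants. For a path $\gamma$, let $|\gamma|$ be its length and $P(\gamma)$ the product of its transition probabilities.
\begin{itemize}
\item The \emph{beta function} $\beta_P(s)$, $s\in\RR$, is the spectral radius of the matrix with entries $\sum_{e:i\to j}P(e)^s$ (Tuncel \cite{T}).
\item The group $\Lambda_P\subset\ZZ\times\RR_{>0}$ is generated by the pairs $(|\gamma|,P(\gamma))$, where $\gamma$ ranges over the closed paths.
\end{itemize}
The projection of $\Lambda_P$ to $\ZZ$ has image $p\ZZ$, where $p$ is the period. Its kernel is Krieger's ratio group $\Delta_P$. When $p=1$, its fiber over $1$ is the canonical coset $c_P\Delta_P$ of Parry and Schmidt. Thus, for mixing chains, knowing $\Lambda_P$ is the same as knowing $\Delta_P$ and $c_P\Delta_P$.

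Our main result is proved in Sec.~\ref{s.magic}:

\begin{theorem}\label{t.main}
For Markov chains $P$ and $Q$, the following are equivalent:
\begin{enumerate}
\item $\beta_P=\beta_Q$ and $\Lambda_P=\Lambda_Q$;
\item there is a magic word isomorphism carrying $\mu_P$ to $\mu_Q$;
\item there is a finitary isomorphism whose coding times, in both directions, have exponential tails;
\item there is a finitary isomorphism whose coding times, in both directions, have finite expectation.
\end{enumerate}
\end{theorem}

The implication (4)$\implies$(1) is due to Krieger \cite{K}, Parry and Schmidt \cite{PS} and Schmidt \cite{S}. The converse, for mixing chains, is recorded as the \emph{Good Finitary Conjecture} in Boyle's list of open problems \cite{B}; to our knowledge it has remained open. Our contribution is the stronger implication (1)$\implies$(2).

\subsection{Finite equivalence}
Two chains are \emph{finitely equivalent} if they are finite-to-one block factors of a common chain. The beta function is an invariant of this relation, and it was conjectured to be complete (see \cite{PT}). Marcus and Tuncel \cite{MT} refuted this. In Sec.~\ref{s.cover} we show that the conjecture becomes true if a magic word isomorphism is allowed between the extensions. A \emph{finite cover} of $P$ is a Markov chain whose graph covers that of $P$, with the lifted transition probabilities.

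\begin{theorem}\label{t.cover}
Two Markov chains have the same beta function if and only if they have finite covers which are isomorphic by a measure-preserving magic word isomorphism.
\end{theorem}

\subsection{Almost-Borel classification}
Following \cite{BB}, a Borel set is \emph{almost null} if it is null for every nonatomic ergodic measure. An \emph{almost-Borel isomorphism} is a Borel conjugacy between complements of almost null sets. Such a map $\psi$, between subsystems of $X_P$ and $X_Q$, \emph{preserves weights} if
\[
 P(\omega_0)=Q(\psi(\omega)_0)\,\frac{u(S\omega)}{u(\omega)}
\]
off an almost null set, for some positive Borel function $u$ taking countably many values.

Choose a basis of the multiplicative group generated by the numbers $P(e)$, and let $w(e)$ be the vector of exponents of $P(e)$. The means $\int w(\omega_0)\,d\mu$ of the invariant measures form the \emph{weight-per-symbol polytope} of \cite{MT}. Let $X_P^\circ$ be the set of points along which the averages of $w$ converge to a point in the relative interior of this polytope. In Sec.~\ref{s.borel} we prove:

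\begin{theorem}\label{t.borel}
There is a weight-preserving almost-Borel isomorphism between $X_P^\circ$ and $X_Q^\circ$ if and only if $\beta_P=\beta_Q$ and $\Lambda_P=\Lambda_Q$.
\end{theorem}

When $\mu_P$ is the measure of maximal entropy, the polytope is a point and $X_P^\circ=X_P$. The invariants then reduce to entropy and period, as in \cite{H,BB}.

\subsection{The renewal heuristic}
Cut a sample path of $P$ at the end of each occurrence of a long word $V$. The pieces are independent, and a power series $f$ in several variables counts them by length and weight. If the paths of $Q$ can be cut into pieces counted by the same $f$, then exchanging pieces gives the isomorphism. The existence of such a cutting reduces to two inequalities between coefficients of power series.

For pieces of typical weight, these inequalities come from a spectral gap. But a magic word isomorphism must match pieces of every weight. Near the boundary of the polytope, where the obstructions of \cite{MT} live, the gap can close.

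We explore all weights by tilting the chains with a parameter $x\in\RR_{>0}^d$, and compare two effects. The gap closes at most like a fixed power of $x$, because it is semialgebraic. The probability of a suitable $V$ decays like an arbitrarily large power of $x$. The second effect wins, uniformly in $x$.

The closest earlier work is that of G\'omez \cite{G}, who studied magic word isomorphisms of chains through matrices of power series, and of Boyle, Buzzi and G\'omez \cite{BBG}. The latter built such isomorphisms for measures of maximal entropy by comparing the zeta functions of loop systems, and we borrow that comparison from them. Beta functions of several variables come from \cite{MT}. The cutting procedure is a weighted form of Kraft's construction of prefix codes, with synchronization as in \cite{Sch}.

\section{Definitions and background}\label{s.back}

\subsection{Finitary codes}\label{ss.fin}
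Let $\varphi:(X_P,\mu_P)\to(X_Q,\mu_Q)$ be an isomorphism. Its \emph{coding time} at $\omega$ is the least $k$ such that $\varphi(\cdot)_0$ is a.e.\ constant on the cylinder $\omega_{[-k,k]}$. It is \emph{finitary} if the coding times of $\varphi$ and $\varphi^{-1}$ are finite a.e.

Let $\varphi:X'\to Y'$ be a Borel conjugacy between invariant Borel subsets of two edge shifts. A path $U$ is \emph{magic} for $\varphi$ if:
\begin{itemize}
\item $X'$ contains every point in which $U$ occurs infinitely often in both directions;
\item if occurrences of $U$ in $\omega\in X'$ end at times $m<m'$, then $\varphi(\omega)_{(m,m']}$ is a function of the block of $\omega$ running from the start of the first occurrence to $m'$.
\end{itemize}
We call $\varphi$ a \emph{magic word isomorphism} if both $\varphi$ and $\varphi^{-1}$ have a magic word. The waiting time for a given path has exponential tails, so (2)$\implies$(3)$\implies$(4) in Theorem~\ref{t.main}.

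We use the following known result.

\begin{theorem}[\cite{K,PS,S}]\label{t.known}
If two mixing Markov chains are finitarily isomorphic with finite expected coding times in both directions, then they have the same $\beta$, $\Delta$ and $c\Delta$.
\end{theorem}

A chain $P$ of period $p$ is a tower of height $p$ over the mixing chain formed by the paths of length $p$ starting in one cyclic class. That chain has beta function $\beta_P^p$ and group $\{(n/p,y):(n,y)\in\Lambda_P\}$. An isomorphism of chains preserves the period. After composition with a power of $S$, it restricts to the bases of the towers. Conversely, isomorphisms of the bases extend to the towers. These operations respect magic words, integrability of coding times and preservation of weights.

Hence Theorem~\ref{t.known} gives (4)$\implies$(1) for every period, and we need only construct isomorphisms between mixing chains.

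\subsection{Weighted graphs}
A \emph{weighted graph} is a finite strongly connected graph, not a single cycle, with a weight $w(e)\in\ZZ^d$ on each edge. We allow $d=0$. The \emph{degree} of a path is $\deg\gamma=(|\gamma|,w(\gamma))\in\ZZ^{1+d}$, where $w(\gamma)$ is the sum of the weights of its edges.

The graph is \emph{full} if the degrees of its closed paths generate $\ZZ^{1+d}$. The closed paths at any one vertex then already do so.

Let $A(z)$ be the matrix with entries $\sum_{e:i\to j}z^{w(e)}$. The letter $x$ will always denote a point of $\RR_{>0}^d$. The \emph{Perron function} $\beta(x)$ is the spectral radius of $A(x)$. It is a simple eigenvalue, so it is real analytic in $x$. For $\xi=(n,w)\in\ZZ^{1+d}$ put
\[
 \tau_x(\xi)=\beta(x)^{-n}x^w,\qquad \nx=\max(2,x_1^{\pm1},\dots,x_d^{\pm1}).
\]
Thus $\tau_x(\xi+\eta)=\tau_x(\xi)\tau_x(\eta)$. We write $\tau_x(\gamma)$ for $\tau_x(\deg\gamma)$. For fixed $\xi$, both $\tau_x(\xi)$ and its inverse are bounded by a power of $\nx$. Since $\nx\ge2$, any constant is also bounded by a power of $\nx$.

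Let $h_x$ be a positive right eigenvector of $A(x)$. The formula
\[
 P_x(e)=\frac{x^{w(e)}h_x(j)}{\beta(x)h_x(i)}\qquad(e:i\to j)
\]
defines a Markov chain, with measure $\mu_{A,x}$. For closed paths, $P_x(\gamma)=\tau_x(\gamma)$. The measure $\mu_{A,x}$ is the unique invariant measure maximizing $h(\mu)+\log x\cdot\int w\,d\mu$, and the maximum is $\log\beta(x)$.

In a \emph{higher block presentation}, the vertices are the paths of some fixed length, and the edges are the paths one step longer, weighted by their last edge. This changes neither the degrees of closed paths, nor $\beta$, nor the measures $\mu_{A,x}$.

\subsection{Loops and their series}
Fix a base vertex $a$. The \emph{alphabet} $\cA$ of the graph is the set of paths from $a$ to $a$ of positive length with no intermediate visit to $a$. Its elements are \emph{letters}. The \emph{words} over $\cA$ are exactly the closed paths at $a$. Lengths are always counted in edges.

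We work in $\ZZ[z_1^{\pm1},\dots,z_d^{\pm1}][[t]]$. Write $T^\xi=t^nz^w$ and $T^\gamma=T^{\deg\gamma}$, and let $F[\xi]$ be the coefficient of $T^\xi$ in $F$. Inequalities between series are coefficientwise. For any set of letters $\cA$, put
\[
 g_\cA=\sum_{U\in\cA}T^U,\qquad G_\cA=\frac1{1-g_\cA},\qquad
 \Pi_\cA=t\partial_t\log G_\cA=(t\partial_tg_\cA)\,G_\cA .
\]
Then $G_\cA[\xi]$ counts the words of degree $\xi$, and $\Pi_\cA[\xi]$ counts each of them with multiplicity the length of its first letter. So, for $n\geq1$, we have $G_\cA[\xi]\le\Pi_\cA[\xi]$. Concatenation is injective on pairs of words of given degrees, so
\begin{equation}\label{e.super}
 G_\cA[\xi]\,G_\cA[\eta]\le G_\cA[\xi+\eta].
\end{equation}

If $\cA$ is the alphabet of the graph, the interpretation of $\tau_x$ as a probability gives
\begin{equation}\label{e.prob}
 \sum_{U\in\cA}\tau_x(U)=1,\qquad G_\cA[\xi]\,\tau_x(\xi)\le1 .
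\end{equation}
If $A_a$ denotes $A$ with row and column $a$ removed, Cramer's rule gives
\begin{equation}\label{e.det}
 G_\cA=\det(I-tA_a(z))/\det(I-tA(z)).
\end{equation}

\subsection{From chains to weighted graphs}\label{ss.normal}
For $\delta\in\RR_{>0}^d$, write $\delta^s=(\delta_1^s,\dots,\delta_d^s)$.

\begin{lemma}\label{l.curve}
Let $\delta_1,\dots,\delta_d$ be multiplicatively independent. If two Perron functions agree at $\delta^s$ for all $s\in\RR$, then they are equal.
\end{lemma}

\begin{proof}
Their difference is analytic on a connected set and algebraic over $\RR(x)$. Suppose it is not identically zero, and clear denominators in its minimal polynomial. The constant term is a nonzero polynomial $H(x)$ which vanishes wherever the difference does. So $H(\delta^s)=0$ for all $s$. This is impossible, since distinct monomials give linearly independent exponential functions of $s$.
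\end{proof}

For a chain $P$, write $[\gamma]=(|\gamma|,P(\gamma))$, using additive notation in $\ZZ\times\RR_{>0}$. Choose a path $\pi_i$ from a base vertex to each vertex $i$. For an edge $e:i\to j$,
\begin{equation}\label{e.lambda}
 \lambda(e):=[\pi_i]+[e]-[\pi_j]\in\Lambda_P,
\end{equation}
as one sees by appending a path from $j$ back to the base vertex.

Now let $P,Q$ be mixing chains satisfying condition (1) of Theorem~\ref{t.main}. Their common group is free abelian, with a basis of the form $(1,\delta_0),(0,\delta_1),\dots,(0,\delta_d)$. Put $\delta=(\delta_1,\dots,\delta_d)$.

By mixing, the $\pi_i$ can be chosen of equal length. Then $\lambda(e)=(1,\delta_0\delta^{w(e)})$ for a unique $w(e)\in\ZZ^d$. This makes the graph of $P$ a full weighted graph, with matrix $A$ say, and
\[
 P(e)=\delta_0\,\delta^{w(e)}P(\pi_j)/P(\pi_i).
\]
Hence $\mu_P=\mu_{A,\delta}$ and $\beta_P(s)=\delta_0^s\,\beta(\delta^s)$. Do the same for $Q$, obtaining a matrix $B$. By Lemma~\ref{l.curve}, \emph{the two full weighted graphs have the same Perron function.}

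\section{Estimates uniform in the weights}\label{s.est}

The goal of this section is Proposition~\ref{p.dom}, which guarantees that there are many words of a given degree. It rests on three ingredients.

\subsection{A lower bound}
The upper bound in \eqref{e.prob} is sharp up to polynomial factors, in the following sense. The proof is in Appendix~\ref{s.app}.

\begin{proposition}\label{p.lower}
Let $\cA$ be the alphabet of a full weighted graph. There is $K$ such that, for all $\xi=(n,w)$ with $n\ge1$,
\[
 G_\cA[\xi]\ \ge\ \Bigl\lfloor\,\inf_x\ (n\nx)^{-K}\,\beta(x)^n x^{-w}\Bigr\rfloor .
\]
\end{proposition}

The factor $\nx^{-K}$ is essential. It makes the bound vacuous on the boundary of the polytope, where the Perron function does not determine which degrees occur.

\subsection{Rare letters}

\begin{lemma}\label{l.rare}
A full weighted graph has a higher block presentation and a base vertex with the following properties, for some constants $c,C,\ell>0$.
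\begin{enumerate}
\item The alphabet $\cA$ contains letters $V_0,V_1,\dots$ of strictly increasing lengths, with $|V_i|\le\ell(i+1)$ and $\tau_x(V_i)\le\nx^{-ci}$ for all $x$.
\item For all large $j$, the set $\cA_j:=\cA\setminus\{V_i:i\ge j\}$ is, up to a degree-preserving bijection, the alphabet of a full weighted graph. Its Perron function satisfies
\[
 \beta_j(x)\ge(1-C\nx^{-cj})\,\beta(x)\quad\text{for all }x.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be a closed path using every edge, and let $m=\min_eP_x(e)$. Then $\tau_x(\gamma)\le m$. Also $m\le1/2$, since some vertex has two outgoing edges.

Every closed path $\sigma$ satisfies $m^{|\sigma|}\le\tau_x(\sigma)\le1$. By fullness, each coordinate $x_k$ is a fixed product of integer powers of such numbers $\tau_x(\sigma)$. Thus $\nx\le m^{-1/c}$ for some $c>0$ independent of $x$, and
\[
 \tau_x(\gamma)\le\nx^{-c}.
\]

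The number of paths of a given length tends to infinity with the length. So some higher block presentation has a vertex $a$ not visited by $\gamma$. In that presentation, let $\alpha$ and $\alpha'$ be shortest paths from $a$ to the initial vertex of $\gamma$ and back. Then $V_i:=\alpha\gamma^i\alpha'$ is a letter. As $\tau_x(\alpha\alpha')\le1$, this proves (1).

The set $\cA_j$ is a regular language over the edges, and none of its elements is a proper prefix of another. Take a trim deterministic finite automaton recognizing it, with no edge entering the initial state. Identify the terminal states with the initial one, and give each edge the weight of its label. This is a finite strongly connected graph with alphabet $\cA_j$. It is full for large $j$, because finitely many letters of $\cA$ suffice to generate $\ZZ^{1+d}$.

Put $r=\sum_{i\ge j}\tau_x(V_i)$. Then $r\le C\nx^{-cj}$ with $C=(1-2^{-c})^{-1}$, and $r<1$ for large $j$. Since every letter has length at least $1$, \eqref{e.prob} gives
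\[
 \sum_{U\in\cA_j}\bigl((1-r)\beta(x)\bigr)^{-|U|}x^{w(U)}\ \ge\ \frac1{1-r}\sum_{U\in\cA_j}\tau_x(U)=1 .
\]
The left side equals $1$ when $(1-r)\beta(x)$ is replaced by $\beta_j(x)$. Hence $\beta_j(x)\ge(1-r)\beta(x)$.
\end{proof}

\subsection{The spectral gap}\label{ss.gap}
From here through Sec.~\ref{s.magic}, we fix two full weighted graphs, with matrices $A,B$ and the same Perron function $\beta$. In particular they have the same functions $\tau_x$.

We present them as in Lemma~\ref{l.rare}, with base vertices $a,b$, alphabets $\cA,\cB$, rare letters $V_i\in\cA$ and $W_i\in\cB$, and common constants $c,C,\ell$. Let
\[
 E:=G_\cB/G_\cA=(1-g_\cA)\,G_\cB .
\]
This series has integer coefficients, of either sign.

\begin{lemma}\label{l.gap}
There is $D\ge1$ such that the following holds for every large enough $C_0$, with $\kappa=\kappa(x):=\nx^{-C_0}$. For all $x$ and all $\xi=(n,w)$ with $n\geq0$,
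\begin{align}
 \bigl|(\Pi_\cA-\Pi_\cB)[\xi]\bigr|\,\tau_x(\xi)&\le D\,e^{-\kappa n},\label{e.gap1}\\
 \bigl|E[\xi]\bigr|\,\tau_x(\xi)&\le(4/\kappa)^D\,e^{-\kappa n/2}.\label{e.gap2}
\end{align}
\end{lemma}

\begin{proof}
The minimal polynomial $q$ of the analytic function $\beta$ over $\mathbb Q(z)$ divides the characteristic polynomials of $A(z)$ and $B(z)$. Write these as $qq_A$ and $qq_B$. By Gauss's lemma, $q,q_A,q_B$ are monic with Laurent polynomials in $z$ as coefficients. In \eqref{e.det} the factor coming from $q$ cancels, so
\begin{equation}\label{e.prod}
 E(t,z)=\prod_{k=1}^D\bigl(1-\lambda_k(z)t\bigr)^{\pm1}.
\end{equation}
Here the $\lambda_k(z)$ are the roots of $q_A$ and $q_B$ and the eigenvalues of $A_a(z)$ and $B_b(z)$.

Let $z\in(\mathbb C^*)^d$, with vector of moduli $x$. We claim that $|\lambda_k(z)|<\beta(x)$ for every $k$.

For the eigenvalues of $A_a(z)$, this holds because a proper principal submatrix of the irreducible matrix $A(x)$ has smaller spectral radius.

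A root $\lambda$ of $q_A$ is an eigenvalue of $A(z)$, so $|\lambda|\le\beta(x)$. Suppose $\lambda=e^{i\theta}\beta(x)$. By Wielandt's theorem \cite[Thm.~8.4.5]{HJ}, $A(z)$ is conjugate to $e^{i\theta}A(x)$ by a unitary diagonal matrix. Hence
\[
 z^{w(\gamma)}=e^{i\theta|\gamma|}x^{w(\gamma)}\quad\text{for every closed path }\gamma.
\]
By fullness, $z=x$ and $e^{i\theta}=1$. Then $\beta(x)$ is a root of both $q$ and $q_A$, which contradicts its simplicity. The same arguments apply to $B$, and the claim follows.

Thus $1-\max_k|\lambda_k(z)|/\beta(x)$ is a positive, continuous, semialgebraic function of $z$. Its minimum over the compact set $\{\nx\le R\}$ is a positive, nonincreasing, semialgebraic function of $R\ge2$. A semialgebraic function of one variable grows at most polynomially \cite[Prop.~2.6.1]{BCR}, so this minimum is at least $R^{-C_0}$ once $C_0$ is large. Therefore
\[
 |\lambda_k(z)|\le e^{-\kappa(x)}\beta(x).
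\]

The coefficient of $t^n$, $n\geq 1$, in $\Pi_\cB-\Pi_\cA=t\partial_t\log E$ is a signed sum of the $\lambda_k(z)^n$. Cauchy's estimate on the torus $|z_k|=x_k$ gives \eqref{e.gap1}.

For $z$ on that torus and $|t|\le e^{\kappa/2}/\beta(x)$, each factor of \eqref{e.prod} is holomorphic in $t$ and has modulus at most $4/\kappa$. Cauchy's estimate in $(t,z)$ gives \eqref{e.gap2}.
\end{proof}

\subsection{Domination}
Fix $C_0$ as in Lemma~\ref{l.gap}, large enough that
\begin{equation}\label{e.kappa}
 \kappa(x)\,\ell\le c\log2\quad\text{for all }x.
\end{equation}
Then use Lemma~\ref{l.rare} to fix $j$ such that $\cA_j$ is the alphabet of a full weighted graph with
\begin{equation}\label{e.j}
 \beta_j(x)\ge e^{-\kappa(x)/4}\beta(x)\quad\text{for all }x.
\end{equation}

\begin{proposition}\label{p.dom}
For every $L\geq 1$ there is $L'$ with the following property. Suppose that an integer $N$ and a degree $\xi=(n,w)$, $n\ge1$, satisfy
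\[
 N\,\tau_x(\xi)\le n^L\,\nx^{-L'}e^{-\kappa(x)n/2}\quad\text{for all }x.
\]
Then $N\le G_{\cA_j}[\xi]$ and $N\le G_\cB[\xi]$.
\end{proposition}

\begin{proof}
Let $K$ satisfy Proposition~\ref{p.lower} for both $\cA_j$ and $\cB$. For suitable $L'$, and all $n$ and $x$,
\[
 n^{L+K}e^{-\kappa n/4}\le\bigl(4(L+K)/\kappa\bigr)^{L+K}\le\nx^{L'-K}.
\]
The hypothesis then gives
\[
 N\le(n\nx)^{-K}\bigl(e^{-\kappa/4}\beta(x)\bigr)^nx^{-w}\quad\text{for all }x.
\]
Now apply \eqref{e.j} and Proposition~\ref{p.lower}, using that $N$ is an integer.
\end{proof}

\section{Magic word isomorphisms}\label{s.magic}

By Sec.~\ref{ss.fin} and Sec.~\ref{ss.normal}, Theorem~\ref{t.main} follows from the case $x=\delta$ of the next result.

\begin{theorem}\label{t.graph}
Let two full weighted graphs, with matrices $A$ and $B$, have the same Perron function. Then there is a magic word isomorphism $\varphi$ between their edge shifts such that:
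\begin{enumerate}
\item $\varphi$ carries $\mu_{A,x}$ to $\mu_{B,x}$ for every $x$;
\item $w(\omega_0)-w(\varphi(\omega)_0)$ is the coboundary of a Borel function with values in $\ZZ^d$.
\end{enumerate}
\end{theorem}

The conclusion is unaffected by higher block presentations, so we keep the setting of Sec.~\ref{ss.gap}. We first give a criterion for cutting the paths of $B$ according to a prescribed series, and then verify it.

\subsection{Synchronized prefix codes}
A \emph{prefix code} over $\cB$ is a set of nonempty words, none of which is a proper prefix of another. Its \emph{series} is the sum of $T^U$ over its elements $U$.

\begin{lemma}\label{l.code}
Let $f\ge0$ be a series divisible by $t$, let $W\in\cB$, and put $Z=(1-f)G_\cB$. Suppose that
\[
 Z\ge0\qquad\text{and}\qquad T^WZ\le f .
\]
Then there is a prefix code over $\cB$ with series $f$ such that $W$ is a codeword and every word ending in $W$ is a concatenation of codewords.
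\end{lemma}

\begin{proof}
By induction on length, we select \emph{live} words, counted by $Z$, and codewords, counted by $f$. The empty word is live.

Let $\xi=(n,w)$ with $n\ge1$. Call a word of degree $\xi$ a \emph{candidate} if it is a live word followed by one letter. By induction there are $(Zg_\cB)[\xi]$ candidates. Since $Z=1-f+Zg_\cB$, this number is $f[\xi]+Z[\xi]$, which is at least $f[\xi]$.

The number of candidates whose last letter is $W$ is $(T^WZ)[\xi]$, which is at most $f[\xi]$. So we can choose $f[\xi]$ candidates as codewords, including all those ending in $W$. The remaining $Z[\xi]$ candidates are declared live.

Every proper prefix of a codeword is live, so the codewords form a prefix code. Reading from the left, each word factors as a concatenation of codewords followed by a live word. No live word ends in $W$, which gives the last assertion. Finally, $W$ is a candidate, hence a codeword.
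\end{proof}

\subsection{A common series}
For a letter $V\in\cA$, put
\[
 \cA'=\cA\setminus\{V\},\qquad f=T^VG_{\cA'}.
\]
This $f$ is the series of the prefix code consisting of the words over $\cA$ which end at their first $V$. We have $1-f=(1-g_\cA)G_{\cA'}$, and so
\begin{equation}\label{e.Z}
 Z:=(1-f)G_\cB=E\,G_{\cA'} .
\end{equation}

\begin{proposition}\label{p.pos}
Let $V=V_i$ with $i\geq j$ large enough. Then $Z\ge0$. Moreover, $T^{W_k}Z\le f$ for all large enough $k$.
\end{proposition}

\begin{proof}
Note that $\cA_j\subset\cA'$, and that $j$ and the constants of Sec.~\ref{s.est} do not depend on $i$.

\medskip\noindent\emph{Positivity of $Z$.}
The series $Z$ equals $1$ at $t=0$. So it suffices to show that $\log Z\ge0$, that is,
\begin{equation}\label{e.log}
 t\partial_t\log Z=\Pi_\cB-\Pi_\cA+\Pi_{\cA'}\ \ge\ 0 .
\end{equation}
Fix $\xi=(n,w)$ with $n\ge1$, and consider the nonnegative integers
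\[
 N_1=(\Pi_\cA-\Pi_{\cA'})[\xi],\qquad N_2=\bigl|(\Pi_\cA-\Pi_\cB)[\xi]\bigr|.
\]

The number $N_1$ counts the words of degree $\xi$ which contain $V$, each with multiplicity at most $n$. Such a word is obtained by inserting $V$, at one of at most $n$ places, into a word of degree $\xi-\deg V$. By \eqref{e.prob} and Lemma~\ref{l.rare},
\[
 N_1\tau_x(\xi)\le n^2\,G_\cA[\xi-\deg V]\,\tau_x(\xi)\le n^2\tau_x(V)\le n^2\nx^{-ci}.
\]
Take the geometric mean of this bound and \eqref{e.gap1}:
\[
 \min(N_1,N_2)\,\tau_x(\xi)\le D^{1/2}\,n\,\nx^{-ci/2}e^{-\kappa n/2}\quad\text{for all }x.
\]
For $i$ large, independently of $\xi$, Proposition~\ref{p.dom} applies with $L=1$. Therefore at least one of the following holds:
\[
 N_1\le G_\cB[\xi]\le\Pi_\cB[\xi],\qquad\text{or}\qquad
 N_2\le G_{\cA_j}[\xi]\le\Pi_{\cA'}[\xi].
\]
Either one implies \eqref{e.log} in degree $\xi$. We now fix $i$, and hence $V$.

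\medskip\noindent\emph{The upper bound.}
Write $\eta=(m,v)$ for a degree in the support of $E$. Since $E=(1-g_\cA)G_\cB$, the norm of $v$ is at most a constant times $m$. So there is an integer $L\ge1$ with
\begin{equation}\label{e.sum}
 \sum_{\eta:\,E[\eta]\ne0}(m+2)^{-L}\le1 .
\end{equation}

Let $\zeta=\deg W_k-\deg V$, with $k$ so large that the length $n_\zeta$ of $\zeta$ is at least $2$. We claim that, for $k$ large and all $\eta$ in the support of $E$,
\begin{equation}\label{e.claim}
 (m+2)^L\,|E[\eta]|\le G_{\cA_j}[\eta+\zeta].
\end{equation}

Put $n=m+n_\zeta$, so that $m+2\le n$. Choose $C_V$ with $1/\tau_x(V)\le\nx^{C_V}$. Lemma~\ref{l.rare} and \eqref{e.kappa} give
\[
 \tau_x(\zeta)\le\nx^{C_V-ck},\qquad e^{\kappa n_\zeta/2}\le\nx^{c(k+1)/2}.
\]
Combining these with \eqref{e.gap2},
\begin{align*}
 (m+2)^L|E[\eta]|\,\tau_x(\eta+\zeta)
 &\le n^L(4/\kappa)^D\,e^{-\kappa m/2}\,\tau_x(\zeta)\\
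 &\le n^L(4/\kappa)^D\,\nx^{C_V+c/2-ck/2}\,e^{-\kappa n/2}.
\end{align*}
The factor $(4/\kappa)^D$ is bounded by a fixed power of $\nx$. So for $k$ large, independently of $\eta$, Proposition~\ref{p.dom} applies and proves \eqref{e.claim}.

Now use \eqref{e.Z}, \eqref{e.claim}, \eqref{e.super} and \eqref{e.sum}, in that order. For every $\xi$,
\begin{align*}
 Z[\xi]&\le\sum_{\eta}|E[\eta]|\,G_{\cA'}[\xi-\eta]\\
 &\le\sum_{\eta:\,E[\eta]\ne0}(m+2)^{-L}\,G_{\cA'}[\eta+\zeta]\,G_{\cA'}[\xi-\eta]\\
 &\le G_{\cA'}[\xi+\zeta]=f[\xi+\deg W_k].
\end{align*}
This is the inequality $T^{W_k}Z\le f$.
\end{proof}

\subsection{The isomorphism}

\begin{proof}[Proof of Theorem~\ref{t.graph}]
Take $V$ and $W=W_k$ from Proposition~\ref{p.pos}. Let $\mathcal F_A$ be the code of words over $\cA$ which end at their first $V$. Let $\mathcal F_B$ be the code over $\cB$ given by Lemma~\ref{l.code}. Both have series $f$, so there is a degree-preserving bijection $\theta:\mathcal F_A\to\mathcal F_B$.

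Let $Y'$ be the set of points of the second shift in which $W$ occurs infinitely often in both directions. Cut such a point at the end of each $W$. By Lemma~\ref{l.code}, each piece is a concatenation of codewords, in a unique way. This gives a \emph{parsing} of the point into codewords. It is the only one: no live word contains $W$, so $W$ can occur in a codeword only as its last letter.

Points of the first shift in which $V$ occurs infinitely often in both directions are parsed by $\mathcal F_A$ in the same way. Let $X'$ be the set of those whose image under $\theta$, applied codeword by codeword in place, lies in $Y'$. This substitution is a Borel conjugacy $\varphi:X'\to Y'$.

The word $W$ is magic for $\varphi^{-1}$. The word $V\theta^{-1}(W)$ is magic for $\varphi$: it ends in $V$, and each of its occurrences produces a $W$ in the image. Since $\theta$ preserves weights, (2) holds, with transfer function the difference of the weights accumulated since the last cut.

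It remains to prove (1). Under $\mu_{B,x}$, consider the event that there is a cut at time $0$. This event is determined by the past, and it implies that the path is at $b$ at time $0$. By the Markov property, given this event and the past, the next codeword equals $U\in\mathcal F_B$ with probability $\tau_x(U)$. The same holds at each later cut.

So the system induced on this event is the Bernoulli shift on $\mathcal F_B$ with probabilities $\tau_x(U)$, and $\mu_{B,x}$ is the normalized tower measure over it with heights $|U|$. The same description holds for $\mu_{A,x}$ and $\mathcal F_A$. As $\theta$ preserves both $\tau_x$ and length, $\varphi$ carries one measure to the other.
\end{proof}

\section{Finite covers}\label{s.cover}

\begin{proof}[Proof of Theorem~\ref{t.cover}]
A finite cover has the same beta function as its base, since positive eigenvectors lift. So the ``if'' part follows from Theorem~\ref{t.main}.

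Assume $\beta_P=\beta_Q$. Choose a basis $\delta_1,\dots,\delta_d$ of the group generated by all transition probabilities of both chains, and weight each edge by its vector of exponents. This identifies $\Lambda_P$ and $\Lambda_Q$ with subgroups of $\ZZ^{1+d}$. By Lemma~\ref{l.curve}, the two weighted graphs have the same Perron function $\beta$. For $u\in\RR^d$,
\[
 \lim_{R\to\infty}\frac1R\log\beta(e^{Ru})=\max_{\gamma\text{ closed}}\frac{u\cdot w(\gamma)}{|\gamma|}.
\]
So the vectors $\deg\gamma/|\gamma|$ have the same convex hull for both graphs. Hence $\Lambda_P$ and $\Lambda_Q$ span the same real subspace, and $\Lambda:=\Lambda_P\cap\Lambda_Q$ has finite index in both.

Let $H=\Lambda_P/\Lambda$. Form the graph with vertices $(i,h)$, $h\in H$, and with an edge $(i,h)\to(j,h+\lambda(e))$ over each $e:i\to j$, where $\lambda$ is given by \eqref{e.lambda}. It is strongly connected, because the closed paths at the base vertex generate the finite group $H$. This defines a finite cover $\tilde P$.

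A closed path $\gamma$ lifts to closed paths exactly when $[\gamma]\in\Lambda$, so $\Lambda_{\tilde P}\subset\Lambda$. Conversely, any element of $\Lambda$ is a difference $[\gamma]-[\gamma']$ of closed paths at the base vertex. It therefore equals
\[
 [\gamma\,(\gamma')^{|H|-1}]-[(\gamma')^{|H|}],
\]
and both terms lie in $\Lambda$. So $\Lambda_{\tilde P}=\Lambda$. Construct $\tilde Q$ in the same way and apply Theorem~\ref{t.main}.
\end{proof}

\section{The almost Borel structure of weighted shifts}\label{s.borel}

We prove Theorem~\ref{t.borel} by the method of \cite{H,BB}, splitting each system into a part of maximal entropy and a universal part. With weights, there is one measure of maximal entropy for each value of the mean weight. Theorem~\ref{t.graph} matches all of these at once.

We use two results from \cite{H}; see also \cite[Sec.~2 and 4]{BB}.
\begin{itemize}
\item[(H1)] A Borel system whose nonatomic ergodic measures all have entropy less than $h$ has an almost-Borel embedding into any mixing shift of finite type of entropy $h$.
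\item[(H2)] Two Borel systems which almost-Borel embed into each other are almost-Borel isomorphic.
\end{itemize}
The isomorphism in (H2) comes from the Schr\"oder--Bernstein construction. It equals the first embedding on an invariant Borel set, and the inverse of the second on the complement. So it preserves weights if the embeddings do.

\subsection{Invariance}
Let $\psi:X_P^\circ\to X_Q^\circ$ be a weight-preserving almost-Borel isomorphism.

An integrable coboundary has mean zero. So $\psi$ preserves the quantity $h(\mu)+s\int\log P\,d\mu$ for nonatomic ergodic $\mu$. The maximum of this quantity is $\log\beta_P(s)$. It is attained at a fully supported Markov measure, and such measures are carried by $X_P^\circ$. Hence $\beta_P\le\beta_Q$, and equality follows by symmetry.

Let $\chi$ be a character of the discrete group $\ZZ\times\RR_{>0}$ which is trivial on $\Lambda_Q$. Apply \eqref{e.lambda} to $Q$, and use that $\psi$ preserves weights. This gives a measurable function $F$ of modulus $1$ with
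\[
 \chi([\omega_0])=F(S\omega)/F(\omega)\qquad\mu_P\text{-a.e.}
\]

For every $k\geq1$, $F$ is the product of $F\circ S^{-k}$ and a function of $\omega_{[-k,-1]}$. Approximate $F$ in $L^2$ by functions of finitely many coordinates and let $k\to\infty$. It follows that $F$ is measurable with respect to the past. Likewise it is measurable with respect to the future.

By the Markov property, $F$ depends only on the vertex at time $0$. So $\chi$ is trivial on $\Lambda_P$. Thus $\Lambda_P\subset\Lambda_Q$, and equality follows by symmetry.

\subsection{Completeness}
Assume that the invariants agree. By Sec.~\ref{ss.fin} and Sec.~\ref{ss.normal}, we may work with two full weighted graphs as in Sec.~\ref{ss.gap}, with edge shifts $X,Y$. The new mean weights are related to those of the introduction by an injective affine map. So $X^\circ$ and $Y^\circ$ are defined by the new weights in the same way.

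Put
\[
 \hh(v)=\inf_x\bigl(\log\beta(x)-v\cdot\log x\bigr).
\]
By convex duality, this is the largest entropy of a measure with mean weight $v$. It is finite exactly on the polytope, which is therefore the same for both graphs. On the interior of the polytope, $\hh$ is continuous and the infimum is attained. So the ergodic measures on $X^\circ$ with entropy $\hh(\int w\,d\mu)$ are exactly the $\mu_{A,x}$.

The empirical measure is a Borel function of the point, and entropy is a Borel function of the measure. So we can split $X^\circ$ into invariant Borel sets $X_{\max}$ and $X_{\rm low}$, the first carrying the measures $\mu_{A,x}$ and the second carrying the others. Split $Y^\circ$ in the same way.

Theorem~\ref{t.graph} gives a weight-preserving almost-Borel isomorphism between $X_{\max}$ and $Y_{\max}$. By (H2) and symmetry, the next proposition completes the proof of Theorem~\ref{t.borel}.

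\begin{proposition}
There is a weight-preserving almost-Borel embedding of $X_{\rm low}$ into $Y_{\rm low}$.
\end{proposition}

\begin{proof}
Up to an almost null set, partition $X_{\rm low}$ into countably many invariant Borel pieces as follows. To each piece is attached an open ball $O$, with closure in the interior of the polytope, a mixing shift of finite type $\Sigma$, and a number $\epsilon>0$, such that
\[
 h(\Sigma)+3\epsilon<\min_{\bar O}\hh .
\]
We require each ergodic measure on the piece to have mean weight in $O$ and entropy less than $h(\Sigma)$. This is possible because the entropies of mixing shifts of finite type are dense in $(0,\infty)$. By (H1), the piece has an almost-Borel embedding $\iota$ into $\Sigma$.

Assign distinct integers $k$ to the pieces. Take each so large that $\cB_k=\cB\setminus\{W_i:i\ge k\}$ is the alphabet of a full weighted graph with Perron function at least $e^{-\epsilon}\beta$ (Lemma~\ref{l.rare}).

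Fix a piece. We have $\nx^K\le2^K\max_{\|u\|_\infty\le K}x^u$. So Proposition~\ref{p.lower} gives a constant $K$ such that, for $\xi=(n,w)$ with $n>|W_k|$,
\[
 G_{\cB_k}[\xi-\deg W_k]\ge
 \Bigl\lfloor(2n)^{-K}e^{-\epsilon n}\min_{\|u\|_\infty\le K}e^{\,n\hh((w+u)/n)}\Bigr\rfloor .
\]
If $w/n\in O$ and $n$ is at least some $n_0$, this exceeds the number of $n$-blocks of $\Sigma$. For each such $\xi$, fix an injection from these $n$-blocks to the words of degree $\xi$ which consist of $W_k$ followed by a word over $\cB_k$.

Let $\Omega_N$ be the set of points whose forward averages of $w$ over $n$ steps lie in $O$ for all $n\ge N$. Almost every orbit in the piece meets some $\Omega_N$ with $N\ge n_0$. Take the least such $N$, which is an invariant Borel function. Using a countable Borel coloring of the aperiodic points, select in a Borel way a maximal subset of $\Omega_N$ whose elements are at least $N$ steps apart along orbits.

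By recurrence, the selected points cut almost every orbit into finite blocks. Each block has a degree $\xi=(n,w)$ with $n\ge n_0$ and $w/n\in O$. Replace it by the word of degree $\xi$ which encodes the corresponding block of $\iota(\omega)$.

This defines an equivariant Borel map which preserves weights. From the image we recover $k$, as the largest index of a letter $W_i$ which occurs. The occurrences of $W_k$ then give the cuts, the blocks give $\iota(\omega)$, and this gives $\omega$. So the map is injective on the union of all the pieces. It preserves entropies and mean weights, so its image lies in $Y_{\rm low}$ up to an almost null set.
\end{proof}

\section{Open problems}

Theorem~\ref{t.borel} leaves out the measures on the boundary of the polytope. They are carried by the subgraphs which Marcus and Tuncel attach to its faces. A classification including them should play the role that the reducible case plays in \cite{BB}.

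\begin{pbm}
Classify all of $X_P$ up to weight-preserving almost-Borel isomorphism.
\end{pbm}

Our construction is symmetric, and so are the hypotheses of Theorem~\ref{t.known}.

\begin{pbm}
For chains of equal entropy, when is there a finitary factor map from $P$ onto $Q$ with finite expected coding time?
\end{pbm}

Finally, we used the finiteness of the graphs both in the semialgebraic gap estimate and in Proposition~\ref{p.lower}. Neither is available for the countable state shifts which code surface diffeomorphisms.

\begin{pbm}
Find an analogue of Theorem~\ref{t.main} for exponentially recurrent countable state chains.
\end{pbm}

\appendix
\section{Counting closed paths}\label{s.app}

We prove Proposition~\ref{p.lower} by the method of types. Constants depend only on the weighted graph.

A \emph{circulation} is a nonnegative real function $\phi$ on the edges with equal inflow and outflow at every vertex. Let $\phi_i$ be the outflow at $i$, and put
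\[
 \deg\phi=\sum_e\phi(e)\,(1,w(e)),\qquad
 H(\phi)=\sum_i\phi_i\log\phi_i-\sum_e\phi(e)\log\phi(e).
\]
The function $H$ is continuous, concave and homogeneous of degree one. On circulations of total mass $1$, it is the entropy of the associated Markov measure. Thus $\log\beta(x)$ is the maximum of $H(\phi)+\log x\cdot\sum_e\phi(e)w(e)$ over those circulations. By convex duality, for any $\eta$ of positive length,
\begin{equation}\label{e.dual}
 \inf_x1/\tau_x(\eta)=\max\{e^{H(\phi)}:\deg\phi=\eta\},
\end{equation}
where the maximum of the empty set is $0$.

Let $R$ be the finite set of integer vectors of the form $\sum_\sigma y_\sigma\deg\sigma$, where $\sigma$ ranges over the simple cycles and $0\le y_\sigma\le1$. By fullness, each $r\in R$ is a difference $p_r-q_r$ of degrees of closed paths at $a$.

Let $\zeta_0$ be the degree of a closed path at $a$ using every edge, and put $\zeta=\zeta_0+\sum_{r\in R}q_r$. Then, for every $r\in R$, there is a closed path $\gamma_r$ of degree $\zeta+r$ which uses every edge.

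Let $\xi=(n,w)$ with $n$ greater than the length of $\zeta$. We claim that, for some constant $K_1$,
\begin{equation}\label{e.shift}
 G_\cA[\xi]\ge(2n)^{-K_1}\inf_x1/\tau_x(\xi-\zeta).
\end{equation}

We may assume that the infimum is positive. Let $\phi$ attain the maximum in \eqref{e.dual} for $\eta=\xi-\zeta$. Decompose it as $\phi=\sum_\sigma y_\sigma1_\sigma$ with $y_\sigma\ge0$, where $1_\sigma$ counts the edges of $\sigma$. The vector
\[
 r=\xi-\zeta-\sum_\sigma\lfloor y_\sigma\rfloor\deg\sigma
\]
belongs to $R$. So
\[
 \psi:=\sum_\sigma\lfloor y_\sigma\rfloor1_\sigma+1_{\gamma_r}
\]
is an integer circulation of degree $\xi$, positive on every edge. It lies at bounded distance from $\phi$, and hence $H(\psi)\ge H(\phi)-O(\log2n)$.

Replace each edge $e$ by $\psi(e)$ labelled copies. The resulting graph is connected and Eulerian. By the BEST theorem \cite{AB}, it has at least $\prod_i(\psi_i-1)!$ Eulerian circuits starting at $a$. Forgetting the labels and using Stirling's formula,
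\[
 G_\cA[\xi]\ge\frac{\prod_i(\psi_i-1)!}{\prod_e\psi(e)!}\ge e^{H(\psi)-O(\log2n)} .
\]
This proves \eqref{e.shift}.

Since $\tau_x(\zeta)$ is bounded below by a fixed negative power of $\nx$, \eqref{e.shift} gives Proposition~\ref{p.lower} for these $n$. Finitely many values of $n$ remain. For them, evaluation at $x=(1,\dots,1)$ shows that the infimum in the proposition is less than $1$ once $K$ is large. \qed

\begin{thebibliography}{99}

\bibitem{AB} T. van Aardenne-Ehrenfest and N. G. de Bruijn, \emph{Circuits and trees in oriented linear graphs}, Simon Stevin 28 (1951), 203--217.

\bibitem{AM} R. L. Adler and B. Marcus, \emph{Topological entropy and equivalence of dynamical systems}, Mem. Amer. Math. Soc. 20 (1979), no. 219.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{B} M. Boyle, \emph{Open problems in symbolic dynamics}, Contemp. Math. 469 (2008), 69--118.

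\bibitem{BB} M. Boyle and J. Buzzi, \emph{The almost Borel structure of surface diffeomorphisms, Markov shifts and their factors}, J. Eur. Math. Soc. 19 (2017), 2739--2782; arXiv:1409.7330.

\bibitem{BBG} M. Boyle, J. Buzzi and R. G\'omez, \emph{Almost isomorphism for countable state Markov shifts}, J. Reine Angew. Math. 592 (2006), 23--47.

\bibitem{G} R. G\'omez, \emph{Positive K-theory for finitary isomorphisms of Markov chains}, Ergodic Theory Dynam. Systems 23 (2003), 1485--1504.

\bibitem{H} M. Hochman, \emph{Isomorphism and embedding of Borel systems on full sets}, Acta Appl. Math. 126 (2013), 187--201.

\bibitem{HJ} R. A. Horn and C. R. Johnson, \emph{Matrix Analysis}, Cambridge Univ. Press, 1985.

\bibitem{KS} M. Keane and M. Smorodinsky, \emph{Finitary isomorphisms of irreducible Markov shifts}, Israel J. Math. 34 (1979), 281--286.

\bibitem{K} W. Krieger, \emph{On the finitary isomorphisms of Markov shifts that have finite expected coding time}, Z. Wahrsch. Verw. Gebiete 65 (1983), 323--328.

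\bibitem{MT} B. Marcus and S. Tuncel, \emph{The weight-per-symbol polytope and scaffolds of invariants associated with Markov chains}, Ergodic Theory Dynam. Systems 11 (1991), 129--180.

\bibitem{P} W. Parry, \emph{Finitary isomorphisms with finite expected code lengths}, Bull. London Math. Soc. 11 (1979), 170--176.

\bibitem{PS} W. Parry and K. Schmidt, \emph{Natural coefficients and invariants for Markov-shifts}, Invent. Math. 76 (1984), 15--32.

\bibitem{PT} W. Parry and S. Tuncel, \emph{On the classification of Markov chains by finite equivalence}, Ergodic Theory Dynam. Systems 1 (1981), 303--335.

\bibitem{S} K. Schmidt, \emph{Invariants for finitary isomorphisms with finite expected code lengths}, Invent. Math. 76 (1984), 33--40.

\bibitem{Sch} M.-P. Sch\"utzenberger, \emph{On synchronizing prefix codes}, Information and Control 11 (1967), 396--401.

\bibitem{T} S. Tuncel, \emph{Conditional pressure and coding}, Israel J. Math. 39 (1981), 101--112.

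\end{thebibliography}

\end{document}
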